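# Weak Poincaré inequalities for two-dimensional Yang–Mills theory: a spectral gap uniform in the lattice spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Langevin dynamics of two-dimensional lattice Yang–Mills theory with the heat kernel action. For every compact simply connected structure group, we prove a lower bound on the spectral gap that is uniform in the lattice spacing, the volume and the boundary condition. The bound therefore holds at all couplings and persists along the continuum limit. We also determine which groups admit such a bound: on the plane, exactly the semisimple ones, and on rectangles with frozen boundary, exactly the simply connected ones. The proof rests on a Weak Poincaré Inequality (WPI), which we obtain from the irreducibility of an auxiliary Markov kernel on a space of loops.

## 1 Introduction

Our subject is the speed at which the Langevin dynamics of two-dimensional Yang–Mills theory reaches equilibrium. A configuration attaches an element $U_b$ of a compact Lie group $G$ to each link $b$ of a square lattice of spacing $\varepsilon$, and $\mu$ denotes the Yang–Mills measure. We ask when

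$$\mathrm{var}_\mu(f)\leqslant C\cdot\sum_b\mu\big(|\nabla_bf|^2\big)\tag{1}$$

holds with a constant that depends neither on $\varepsilon$ nor on the size of the system. The sum is the Dirichlet form of the Langevin dynamics on the time scale of its continuum limit, because in two dimensions $\sum_b|\delta U_b|^2$ is a Riemann sum for $\int|\delta A|^2$. Thus (1) says that the stochastic quantisation of Parisi and Wu [23] has a spectral gap which survives the removal of both cutoffs.

Two lines of work lead to this question. (a) Shen, Zhu and Zhu [26] proved volume-independent Poincaré and logarithmic Sobolev inequalities for lattice Yang–Mills theory at strong coupling. The continuum limit lies at the opposite, weak coupling end. (b) Chandra, Chevyrev, Hairer and Shen [11] constructed the continuum dynamics on the torus. Chevyrev and Shen [13] showed that it is the limit of lattice dynamics and preserves the Yang–Mills measure. To our knowledge, no gap uniform in $\varepsilon$ was known for a non-abelian group, even in a fixed volume. We prove (1) uniformly in both $\varepsilon$ and the volume.

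The difficulty is invisible in the static theory, whose plaquette variables are independent. Moving a link changes two plaquettes in opposite ways, so for abelian $G$ the curvature is almost conserved and (1) is false. A proof has to exploit non-commutativity on blocks of side $\varepsilon^{-1}$. When the boundary is frozen, it must also use the topology of $G$.

We bring in the topology through an idea of Andrieu, Lee, Power and Wang [3]. Irreducibility of a Markov kernel already implies a WPI, which can then be passed to other Dirichlet forms by comparison. A WPI excludes bottlenecks between sets of substantial probability. This leaves only small sets, and for those non-commutativity provides a direct estimate.

In Section 2 we define the model and state the main results.

Section 3 treats Brownian bridges in $G$. We construct an irreducible kernel, deduce a WPI that is uniform in the endpoint, and upgrade it to a Poincaré inequality.

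In Section 4 we represent a rectangle of the gauge theory as a Brownian bridge, in one way for each of its rows. Each representation loses a factor $\varepsilon^{-1}$, but their average loses only a constant. We then pass to arbitrary volumes and prove the negative results.

Section 5 discusses related work and what is left open.

**Notation.** Recurring symbols are collected in Appendix A.

## 2 Yang–Mills measures and their Langevin dynamics

### 2.1 Basic definitions

Let $G$ be a non-trivial compact connected Lie group with a bi-invariant metric. Write $\mathsf e$ for its identity and $\mathfrak g$ for its Lie algebra. Let $p_t$ be the heat kernel of $\frac12\Delta$ with respect to normalised Haar measure, and set

$$\kappa(t):=\max p_t/\min p_t .$$

The function $\kappa$ is finite and non-increasing, and $\kappa(t)-1$ decays exponentially as $t\to\infty$.

We use lattice units, so a plaquette has area $\varepsilon^2$. Reversing a link replaces $U_b$ by $U_b^{-1}$, and $U_q$ is the product of the link variables around the plaquette $q$.

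**Definition 1 (Yang–Mills measures).** Let $\Lambda=\{0,\dots,m_1\}\times\{0,\dots,m_2\}$, and let $\omega$ assign values to the links in its boundary. The measure $\mu_\Lambda^\omega$ on the remaining, *interior*, links is proportional to

$$\prod_qp_{\varepsilon^2}(U_q)\prod_b\mathrm dU_b .$$

On the torus $\mathbb T=\mathbb Z/m_1\times\mathbb Z/m_2$, the same formula with all links free defines $\mu_{\mathbb T}$. On $\mathbb Z^2$, we let $\mu_\infty$ be the measure whose marginal on the links of each rectangle is given by the same formula with all links free.

We use one classical property of these measures [14, 20]. Integrating the plaquette weights of a disc of area $A$ over its interior links gives $p_A$ evaluated at the boundary holonomy. An annulus can be cut open into a disc, so there the result is an average of values of $p_A$. In both cases,

$$\min p_A\leqslant\text{the integrated weight}\leqslant\max p_A.\tag{2}$$

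**Definition 2 (Poincaré constant).** For any of these measures, put $\mathcal E(\mu,f):=\sum_b\mu(|\nabla_bf|^2)$, the sum being over free links. Let $C_{\rm P}(\mu)$ be the least $C$ such that $\mathrm{var}_\mu(f)\leqslant C\cdot\mathcal E(\mu,f)$ for all smooth $f$ depending on finitely many links.

The Langevin semigroup $(P_s)$ is the one associated with the closure of this form. Its spectral gap is $1/C_{\rm P}(\mu)$.

### 2.2 Main results

The following two results are proved in Section 4.

**Theorem 3 (Uniform spectral gap).** *Let $G$ be simply connected and let $\delta>0$. There is $C=C(G,\delta)<\infty$ such that, for every $\varepsilon>0$:*

*(a) $C_{\rm P}(\mu_\Lambda^\omega)\leqslant C$ for every rectangle with $\varepsilon m_1,\varepsilon m_2\geqslant\delta$ and every $\omega$;*

*(b) $C_{\rm P}(\mu_{\mathbb T})\leqslant C$ for every torus with $\varepsilon m_1,\varepsilon m_2\geqslant\delta$ and $m_1,m_2\geqslant4$;*

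*(c) $C_{\rm P}(\mu_\infty)\leqslant C$.*

*Statement (c) holds more generally for every semisimple $G$.*

**Proposition 4 (Sharpness).** *There is $c=c(G)>0$ such that, for all small $\varepsilon$:*

*(a) if $G$ is not semisimple, then $C_{\rm P}(\mu_\infty)\geqslant c\cdot\varepsilon^{-2}$;*

*(b) if $G$ is not simply connected, $m_1=m_2=\lceil1/\varepsilon\rceil$ and $\omega\equiv\mathsf e$, then $C_{\rm P}(\mu_\Lambda^\omega)\geqslant\exp(c\cdot\varepsilon^{-2})$;*

*(c) for every $G$, some non-constant gauge-invariant $f$ satisfies $\mathrm{var}_{\mu_\infty}(f)\geqslant c\cdot\mathcal E(\mu_\infty,f)$.*

**Remark 5.** For the stationary dynamics $U(s)$, Theorem 3 gives

$$\big|\mathrm{cov}\big(f(U(0)),g(U(s))\big)\big|\leqslant e^{-s/C}\cdot\mathrm{var}_\mu(f)^{1/2}\cdot\mathrm{var}_\mu(g)^{1/2}.$$

No derivative of $f$ or $g$ appears. The bound thus applies to Wilson loops, and passes to any limit of their two-time distributions as $\varepsilon\to0$.

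### 2.3 Two overlapping blocks

We will use the following standard estimate several times.

**Lemma 6.** *Suppose that the joint law of two random elements $X,Y$ has a density $w$ with respect to a product of probability measures, and that $\sup w\leqslant\kappa\cdot\inf w$. Then every square-integrable random variable $f$ satisfies*

$$\mathrm{var}(f)\leqslant\kappa\cdot\big\{\mathbb E\,\mathrm{var}(f\mid X)+\mathbb E\,\mathrm{var}(f\mid Y)\big\}.$$

*Proof.* The conditional law of $Y$ given $X$ dominates $\kappa^{-1}$ times a fixed probability measure, and likewise with $X$ and $Y$ exchanged. The reversible two-step kernel $X\to Y\to X'$ therefore has Dobrushin coefficient at most $(1-\kappa^{-1})^2$. The same number bounds its norm on centred functions.

Let $\Pi_X,\Pi_Y$ be the conditional expectations, acting on centred variables. We have shown that $\|\Pi_X\Pi_Y\|\leqslant1-\kappa^{-1}$. Hence $\|\Pi_X+\Pi_Y\|\leqslant2-\kappa^{-1}$, which gives the claim. ∎

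## 3 Weak Poincaré inequalities for Brownian bridges in $G$

In this section $G$ is simply connected. Let $\nu_a^T$ be the law of the Brownian bridge $\gamma$ from $\mathsf e$ to $a$ in time $T$, and write $\nu_a=\nu_a^1$. Let $\mathsf H$ be the space of paths $h:[0,T]\to\mathfrak g$ with $h_0=h_T=0$ and $\|h\|_{\mathsf H}^2=\int|\dot h|^2<\infty$.

A *cylinder function* $F$ is a smooth function of $\gamma$ at finitely many times in $(0,T)$. We set

$$\partial_hF(\gamma):=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}F\big(\exp(sh)\gamma\big),\qquad|DF|:=\sup_{\|h\|_{\mathsf H}\leqslant1}\partial_hF .$$

### 3.1 Statements and tools

The first result controls large sets, and the second controls small ones.

**Proposition 7 (WPI).** *There is $\alpha:(0,\infty)\to(0,\infty)$ such that, for all $a\in G$, $r>0$ and cylinder functions $F$,*

$$\mathrm{var}_{\nu_a}(F)\leqslant\alpha(r)\cdot\nu_a(|DF|^2)+r\cdot\|F\|_{\rm osc}^2 .$$

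**Proposition 8 (Small sets).** *There is $\eta>0$ such that, for all $a\in G$ and cylinder functions $F$ with $\nu_a(F\neq0)\leqslant\eta$, we have $\nu_a(F^2)\leqslant\nu_a(|DF|^2)$.*

**Corollary 9.** *Let $\Gamma(T)$ be the least constant such that $\mathrm{var}_{\nu_a^T}(F)\leqslant\Gamma(T)\cdot\nu_a^T(|DF|^2)$ for all $a$ and all cylinder functions $F$. Then $\Gamma$ is bounded on compact subsets of $(0,\infty)$.*

The proofs occupy the rest of the section. We take $T=1$ until Section 3.5, and use the following known facts [17, 18, 19, 22].

**(F1)** The measure $\nu_a$ has full support in the uniform topology. Under it, $\gamma$ is a Hölder continuous semimartingale on $[0,1]$. The process $B_t:=\int_0^t\circ\,\mathrm d\gamma\,\gamma^{-1}$ has a supremum with moments of all orders.

**(F2)** Let $c$ be a piecewise smooth path in $G$ with $c_0=\mathsf e$. The image of $\nu_a$ under $\gamma\mapsto c\gamma$ is $R_c\cdot\nu_{c_1a}$, where

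$$R_c=\frac{p_1(c_1a)}{p_1(a)}\cdot\exp\Big(\int_0^1\langle\dot cc^{-1},\mathrm dB\rangle-\frac12\int_0^1|\dot c|^2\Big).$$

Taking total masses gives $\nu_a\big(\exp\int\langle u,\mathrm dB\rangle\big)\leqslant\kappa(1)\exp\big(\frac12\int|u|^2\big)$ for deterministic piecewise smooth $u$. So all moments of $R_c^{\pm1}$ are bounded in terms of $\|\dot c\|_\infty$. Also, with $(F\circ c)(\gamma):=F(c\gamma)$, we have $|D(F\circ c)|\leqslant C(1+\|\dot c\|_\infty)\cdot|DF|\circ c$.

**(F3)** The operator $D$ is closable in each $\mathrm L^p(\nu_a)$, $1<p<\infty$. Let $\mathbb D$ be the intersection of the domains. For $K\in\mathbb D$ and deterministic $h\in\mathsf H$,

$$\nu_a(\partial_hK)=\nu_a\Big(K\int_0^1\langle\dot h,\mathrm dB\rangle\Big).$$

Each $B_t$ lies in $\mathbb D$, with $\partial_hB_t=h_t+\int_0^t[h,\mathrm dB]$.

**(F4)** (Gross [17].) There is $C<\infty$ such that, for $F\in\mathbb D$,

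$$\mathrm{Ent}_{\nu_{\mathsf e}}(F^2)\leqslant C\cdot\nu_{\mathsf e}\big(|DF|^2+(1+|B_1|^2)F^2\big).$$

### 3.2 A local inequality

Write $\varrho=d(\cdot,\mathsf e)$ and $\psi=\varrho^2/2$. Fix $\delta_0$ below the injectivity radius, and small enough that $\mathrm{Hess}\,\psi\geqslant\frac34$ on $\{\varrho\leqslant\delta_0\}$. Let $O$ be the set of loops with $\sup_t\varrho(\gamma_t)<\delta_0$.

**Lemma 10.** *There is a probability measure $Q=\theta\cdot\nu_{\mathsf e}$, with $\theta$ bounded and almost everywhere positive on $O$, such that for every $p>1$ and every cylinder function $F$,*

$$\mathrm{var}_Q(F)\leqslant C_p\cdot\|F\|_{\rm osc}\cdot\|DF\|_{\mathrm L^p(\nu_{\mathsf e})}.$$

*Proof.* **Step 1: a confined bridge.** On $\{\varrho<\delta_0\}$, put

$$\lambda:=\frac1{\delta_0^2-\varrho^2},\qquad\Phi_t:=\frac\psi{1-t}+\lambda .$$

Gradients are identified with elements of $\mathfrak g$ by right translation. For $t<1$, consider the diffusion started at $\mathsf e$ with

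$$\mathrm dB=\mathrm dW-\nabla\Phi_t(\gamma_t)\,\mathrm dt,$$

where $W$ is a Brownian motion in $\mathfrak g$. Call its law $Q$.

We have $\nabla\lambda=2\lambda^2\nabla\psi$ and $0\leqslant\mathrm{Hess}\,\lambda\leqslant C\lambda^3$. Hence, for $k\geqslant1$,

$$\big(\tfrac12\Delta-\nabla\Phi_t\cdot\nabla\big)\lambda^k\leqslant k\lambda^{k+2}\big(C_k-4\varrho^2\lambda\big)\leqslant C_k'.$$

So $\lambda(\gamma_t)^k+C_k'(1-t)$ is a non-negative local supermartingale. It follows that the diffusion never leaves the ball, and that $\lambda^*:=\sup_{t<1}\lambda(\gamma_t)$ has moments of all orders under $Q$.

Let $n=\dim G$. By the formulas of Girsanov and Itô, the density of $Q$ with respect to Wiener measure, up to time $t$, is

$$(1-t)^{-n/2}\exp\Big(\Phi_0(\mathsf e)-\Phi_t(\gamma_t)+\int_0^tJ_s(\gamma_s)\,\mathrm ds\Big)$$

on paths that remain in the ball, and zero on the others. Here

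$$J_s=\frac{\Delta\psi-n}{2(1-s)}-\frac{2\lambda^2\varrho^2}{1-s}+\frac12\Delta\lambda-\frac12|\nabla\lambda|^2 .$$

The Ricci curvature of $G$ is non-negative, so $\Delta\psi\leqslant n$, and $J$ is bounded above.

The corresponding density of $\nu_{\mathsf e}$ is $p_{1-t}(\gamma_t)/p_1(\mathsf e)$. Moreover, $p_s$ is comparable to $s^{-n/2}e^{-\psi/s}$ on the ball, uniformly for $s\leqslant1$ [19, Section 5.1]. On paths remaining in the ball, the density $\theta_t$ of $Q$ with respect to $\nu_{\mathsf e}$ up to time $t$ is therefore comparable to

$$\exp\Big(-\lambda(\gamma_t)+\int_0^tJ_s(\gamma_s)\,\mathrm ds\Big).$$

Thus $(\theta_t)$ is a bounded $\nu_{\mathsf e}$-martingale. Its limit $\theta$ extends $Q$ to a measure on loops.

For $\gamma\in O$, we have $|J_s(\gamma_s)|\leqslant C(\gamma)\big(1+\varrho(\gamma_s)^2/(1-s)\big)$. This is almost surely integrable, by Hölder continuity at $s=1$. Hence $\theta>0$ almost everywhere on $O$.

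**Step 2: integration by parts.** Let $F$ depend on times at most $t_0<1$. For $\xi\in\mathfrak g$, define

$$A_t\xi:=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\nabla\Phi_t\big(\exp(s\xi)\gamma_t\big)+[\nabla\Phi_t(\gamma_t),\xi].$$

The curves $s\mapsto\exp(s\xi)g$ are geodesics, so $\langle A_t\xi,\xi\rangle=\mathrm{Hess}\,\Phi_t(\xi,\xi)$. In particular,

$$\langle A_t\xi,\xi\rangle\geqslant\frac{3|\xi|^2}{4(1-t)},\qquad\|A_t\|\leqslant\frac{C(\lambda^*)^3}{1-t}.\tag{3}$$

Let $u$ be bounded, progressively measurable and zero after $t_0$. Let $h$ solve $\dot h+Ah=u$ with $h_0=0$. We claim that

$$Q(\partial_hF)=Q\Big(F\int_0^{t_0}\langle u,\mathrm dW\rangle\Big).\tag{4}$$

First suppose that $\Phi$ is replaced by a smooth function on $[0,t_0]\times G$, and that $h$ is any adapted process with $h_0=0$ and bounded derivative. The process $\exp(sh)\gamma$ solves the same equation as $\gamma$, with $W$ replaced by

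$$\int\mathrm{Ad}_{\exp(sh)}\,\mathrm dW+\int\big\{s(\dot h+Ah)+O(s^2)\big\}\,\mathrm dt .$$

The first integral is a Brownian motion. Removing the drift by Girsanov's theorem and differentiating at $s=0$ gives (4), with $u=\dot h+Ah$.

To return to $\Phi$, fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Apply the smooth case to $\Phi\cdot\chi_0(\lambda/m)$, with $h$ stopped at the first time $\sigma_m$ at which $\lambda(\gamma_t)\geqslant m$.

Up to $\sigma_m$, nothing has changed. After $\sigma_m$, the stopped $h$ is bounded by $\|u\|_\infty$, because of (3), and the new matrix $A$ is $O(m^3)$. The two sides of the resulting identity therefore differ from those of (4) by $O\big(m^3Q(\lambda^*\geqslant m)^{1/2}\big)$. This tends to zero, which proves (4).

**Step 3: the variance.** By (3),

$$|h_t|\leqslant\int_0^t\Big(\frac{1-t}{1-s}\Big)^{3/4}|u_s|\,\mathrm ds .$$

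Thus $h_1=0$, and Hardy's inequality gives $\|h/(1-t)\|_{\mathrm L^2[0,1]}\leqslant4\|u\|_{\mathrm L^2[0,1]}$. Using (3) again,

$$\|h\|_{\mathsf H}\leqslant C(\lambda^*)^3\|u\|_{\mathrm L^2[0,1]}.$$

Let $p'$ be conjugate to $p$. By (4), Hölder's inequality and the boundedness of $\theta$,

$$\Big|Q\Big(F\int\langle u,\mathrm dW\rangle\Big)\Big|\leqslant C_p\|DF\|_{\mathrm L^p(\nu_{\mathsf e})}\cdot\Big\|\,\|u\|_{\mathrm L^2[0,1]}\Big\|_{\mathrm L^{2p'}(Q)}.$$

By truncation, this extends to the integrand in the martingale representation $F-Q(F)=\int_0^{t_0}\langle u,\mathrm dW\rangle$. For that integrand, the left side is $\mathrm{var}_Q(F)$. The last factor is at most $C_p\|F\|_{\rm osc}$, by the Burkholder–Davis–Gundy inequality. ∎

### 3.3 Irreducibility and the WPI

We now use the following result of [3, Section 3.2.1], which builds on Gong and Wu [16]. Let $\mathcal T$ be a Markov kernel with invariant probability measure $\pi$. Suppose that it is $\pi$-irreducible, meaning that $\sum_k\mathcal T^k(x,A)>0$ for every $x$ whenever $\pi(A)>0$. Then there is a finite function $\alpha_0$ such that, for all bounded $f$ and $r>0$,

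$$\mathrm{var}_\pi(f)\leqslant\alpha_0(r)\cdot\langle f,(\mathrm{Id}-\mathcal T)f\rangle_\pi+r\cdot\|f\|_{\rm osc}^2.\tag{5}$$

*Proof of Proposition 7.* Let $(c^j)_{j\geqslant1}$ be smooth loops that are uniformly dense among all loops at $\mathsf e$. Let $Q_j$ be the image of $Q$ under $\gamma\mapsto c^j\gamma$. By (F2), $Q_j$ has a density $\theta_j$ with respect to $\nu_{\mathsf e}$. We choose a version that is positive everywhere on the open ball $O_j:=c^jO$.

Lemma 10 with $p=5/4$, followed by (F2) and Hölder's inequality, gives constants $C_j$ with

$$\mathrm{var}_{Q_j}(F)\leqslant C_j\cdot\|F\|_{\rm osc}\cdot\|DF\|_{\mathrm L^{3/2}(\nu_{\mathsf e})}.$$

Choose $\pi_j>0$ with $\sum_j\pi_j\leqslant1$ and $\sum_j\pi_jC_j\leqslant1$, and put $w_j=\theta_j\wedge1$. Let $\mathcal T$ be the kernel that jumps from $\gamma$ according to

$$\sum_j\pi_j\,w_j(\gamma)\,w_j(\gamma')\,\nu_{\mathsf e}(\mathrm d\gamma'),$$

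and otherwise stays at $\gamma$. It is $\nu_{\mathsf e}$-reversible.

The balls $O_j$ cover the loop space, which is connected because $G$ is simply connected. Any two balls are therefore joined by a finite chain of overlapping balls. Each overlap has positive measure, by (F1). Hence $\mathcal T$ is $\nu_{\mathsf e}$-irreducible.

Since $\langle F,(\mathrm{Id}-\mathcal T)F\rangle\leqslant\sum_j\pi_j\mathrm{var}_{Q_j}(F)$, inequality (5) yields

$$\mathrm{var}_{\nu_{\mathsf e}}(F)\leqslant\alpha_0(r)\cdot\|F\|_{\rm osc}\cdot\|DF\|_{\mathrm L^{3/2}(\nu_{\mathsf e})}+r\cdot\|F\|_{\rm osc}^2.\tag{6}$$

For a general endpoint, take $c_t=\exp(t\xi)$ with $c_1=a$ and $|\xi|\leqslant\mathrm{diam}\,G$. Normalise so that $\|F\|_{\rm osc}=1$. By (F2) and Hölder's inequality,

$$\mathrm{var}_{\nu_a}(F)\leqslant\nu_a\big(|F-\nu_{\mathsf e}(F\circ c)|\big)\leqslant\nu_a(R_c^{-1})^{1/2}\cdot\mathrm{var}_{\nu_{\mathsf e}}(F\circ c)^{1/2},$$

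$$\|D(F\circ c)\|_{\mathrm L^{3/2}(\nu_{\mathsf e})}\leqslant C\cdot\nu_a(R_c^4)^{1/6}\cdot\nu_a(|DF|^2)^{1/2}.$$

The moments of $R_c^{\pm1}$ are bounded uniformly in $a$. Applying (6) to $F\circ c$, we obtain

$$\mathrm{var}_{\nu_a}(F)\leqslant Cr^{1/2}+C\alpha_0(r)^{1/2}\nu_a(|DF|^2)^{1/4}.$$

Young's inequality and a change of the parameter $r$ complete the proof. ∎

### 3.4 Small sets

The next lemma is where non-commutativity enters. Put

$$M:=\Big(1+|B_1|^2+\int_0^1|B_t|^2\,\mathrm dt\Big)^{1/2}.$$

**Lemma 11.** *There is $C<\infty$ such that $\nu_a(MF^2)\leqslant C\cdot\nu_a(F^2+|DF|^2)$ for all $a$ and all cylinder functions $F$.*

*Proof.* Normalise so that $\tilde\nu:=F^2\nu_a$ is a probability measure, and put $I=\nu_a(|DF|^2)$. Applying (F3) to $F^2K$ gives

$$\tilde\nu(\partial_hK)=\tilde\nu\Big(K\int\langle\dot h,\mathrm dB\rangle\Big)-2\nu_a(KF\,\partial_hF).\tag{7}$$

For a piecewise smooth scalar function $\ell$, let $Z(\ell):=\int_0^1\ell\,\mathrm dB$. If $\phi$ is a scalar function vanishing at $0$ and $1$, and $\xi\in\mathfrak g$, then

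$$\partial_{\phi\xi}Z(\ell)=\Big(\int\ell\dot\phi\Big)\xi+[\xi,Z(\ell\phi)].\tag{8}$$

Let $(\xi_i)$ be an orthonormal basis of $\mathfrak g$.

Suppose first that $\int\ell=0$ and $\int\ell^2=1$. Take $\dot\phi=\ell$, $h=\phi\xi_i$ and $K=\langle\xi_i,Z(\ell)\rangle$. The bracket in (8) is orthogonal to $\xi_i$, so $\partial_hK=1$. Then (7) gives $\tilde\nu(K^2)\leqslant1+2\tilde\nu(K^2)^{1/2}I^{1/2}$, whence $\tilde\nu(K^2)\leqslant2+4I$. For general $\ell$, it follows that

$$\tilde\nu\Big(\Big|Z(\ell)-B_1\int\ell\Big|^2\Big)\leqslant C(1+I)\int\ell^2.\tag{9}$$

Taking $\ell=\mathbf 1_{[0,t]}$ in (9), we see that it remains only to bound $\tilde\nu(|B_1|)$.

Choose $\phi(t)=1-\cos2\pi t$ and $\ell(t)=-2\cos2\pi t$. Then $\int\ell=0$ and $\int\phi=\int\ell\phi=1$. By (9), the variable

$$Y:=|Z(\ell)|+|Z(\dot\phi)|+|Z(\phi)-B_1|+|Z(\ell\phi)-B_1|$$

satisfies $\tilde\nu(Y^2)\leqslant C(1+I)$. Set

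$$v:=\frac{B_1}{(1+|B_1|^2)^{1/2}},\qquad K_i:=\langle Z(\ell),[\xi_i,v]\rangle,\qquad\partial_i:=\partial_{\phi\xi_i}.$$

By (8), $\partial_iB_1=[\xi_i,Z(\phi)]$, so $|\partial_iv|\leqslant C(1+Y)$. Since $\langle\xi_i,[\xi_i,v]\rangle=0$, formula (8) also gives

$$\partial_iK_i=\big\langle[\xi_i,Z(\ell\phi)],[\xi_i,v]\big\rangle+\big\langle Z(\ell),[\xi_i,\partial_iv]\big\rangle .$$

The centre of $\mathfrak g$ is trivial, so $\sum_i|[\xi_i,\xi]|^2\geqslant c|\xi|^2$ for all $\xi$. Therefore

$$\sum_i\partial_iK_i\geqslant c|B_1|-C(1+Y^2).$$

On the other hand, $|K_i|\leqslant CY$. So (7) bounds $\sum_i\tilde\nu(\partial_iK_i)$ by $C\tilde\nu(Y^2)+C\tilde\nu(Y^2)^{1/2}I^{1/2}$. We conclude that $\tilde\nu(|B_1|)\leqslant C(1+I)$. ∎

*Proof of Proposition 8.* Write $S=\nu_a(F^2+|DF|^2)$. By (F3),

$$\partial_hB_t=h_t+[h_t,B_t]-\int_0^t[\dot h_s,B_s]\,\mathrm ds,$$

and hence $|DM|\leqslant CM$. So for $L\geqslant1$, the cutoff $\chi=\chi_0(M/L)$ satisfies $|D\chi|\leqslant C$. By Lemma 11 we may fix $L$, independently of $a$ and $F$, so that

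$$\nu_a\big(F^2(1-\chi^2)\big)\leqslant S/4.$$

Take $c_t=\exp(t\xi)$ as in the proof of Proposition 7, and put $\tilde F=(F\chi)\circ c$. On $\{M\leqslant2L\}$, the density $R_c$ lies in $[C_L^{-1},C_L]$. An integration by parts shows that, on the same event,

$$B_1(c^{-1}\gamma)=\int_0^1\mathrm{Ad}_{c_t^{-1}}\,\mathrm dB_t-\xi$$

has norm at most $CL$. Thus (F4) gives $\mathrm{Ent}_{\nu_{\mathsf e}}(\tilde F^2)\leqslant C_L'S$.

We also have $\nu_{\mathsf e}(\tilde F\neq0)\leqslant C_L\eta$. By Jensen's inequality,

$$\mathrm{Ent}_{\nu_{\mathsf e}}(\tilde F^2)\geqslant\nu_{\mathsf e}(\tilde F^2)\cdot\log\frac1{C_L\eta}\geqslant C_L^{-1}\nu_a(F^2\chi^2)\cdot\log\frac1{C_L\eta}.$$

For small $\eta$, this gives $\nu_a(F^2\chi^2)\leqslant S/4$. Altogether $\nu_a(F^2)\leqslant S/2$, which is the claim. ∎

### 3.5 From weak to strong inequalities

*Proof of Corollary 9.* First let $T=1$. Suppose that $\nu_a(F)=0$ and $\nu_a(F^2)=1$, and put $I=\nu_a(|DF|^2)$. Choose a smooth $\vartheta:\mathbb R\to\mathbb R$ with $0\leqslant\vartheta'\leqslant1$, $|\vartheta|\leqslant2\eta^{-1/2}$, and $\vartheta(x)=x$ for $|x|\leqslant\eta^{-1/2}$.

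By Chebyshev's inequality, Proposition 8 applies to $F-\vartheta(F)$. We apply Proposition 7 to $\vartheta(F)$ with $r=\eta/64$. This gives

$$1\leqslant\mathrm{var}_{\nu_a}(\vartheta(F))^{1/2}+\|F-\vartheta(F)\|_{\mathrm L^2(\nu_a)}\leqslant\big(\alpha(\eta/64)\cdot I+\tfrac14\big)^{1/2}+I^{1/2}.$$

Hence $\Gamma(1)\leqslant4\big(1+\alpha(\eta/64)^{1/2}\big)^2$. Rescaling the metric shows that $\Gamma(T)<\infty$ for each $T$.

Now let $T<T'\leqslant3T/2$. For a bridge of duration $T'$, apply Lemma 6 to $X=\gamma|_{[T,T']}$ and $Y=\gamma|_{[0,T'-T]}$. These are separated by a time at least $T/2$, so the lemma applies with constant $\kappa(T/2)$.

Given either $X$ or $Y$, the rest of the path is a bridge of duration $T$. A right translation moves its starting point to $\mathsf e$ without affecting $|DF|$. Restricting $h$ to a subinterval can only decrease $|DF|$. Therefore $\Gamma(T')\leqslant2\kappa(T/2)\Gamma(T)$. Finitely many such steps cover any compact interval. ∎

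## 4 Application to Yang–Mills theory

### 4.1 Rectangles as Brownian bridges

Let $H_{x,y}$ be the variable on the link from $(x-1,y)$ to $(x,y)$. Let $V_{x,y}$ be the variable on the link from $(x,y-1)$ to $(x,y)$; we say that this link lies in *row* $y$. The plaquette variables are

$$U_{x,y}=H_{x,y-1}V_{x,y}H_{x,y}^{-1}V_{x-1,y}^{-1},\qquad1\leqslant x\leqslant m_1,\quad1\leqslant y\leqslant m_2 .$$

A gauge transformation $(g_z)$ replaces the variable on the link from $z$ to $z'$ by $g_zU_bg_{z'}^{-1}$. It acts isometrically on each link. On a rectangle, we call $f$ *invariant* if it is unchanged by all transformations supported on interior vertices.

**Lemma 12.** *Let $G$ be any compact connected group, let $1\leqslant j\leqslant m_2$, and put $T=m_1m_2\varepsilon^2$. Suppose that $\omega$ equals $\mathsf e$ on all boundary links, except that $V_{m_1,j}=a$. Then there is a configuration $U(\gamma)$, depending smoothly on $(\gamma_{i\varepsilon^2})_i$, with the following properties.*

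*(a) If $f$ is invariant, the law of $f(U(\gamma))$ under $\nu_a^T$ is the law of $f$ under $\mu_\Lambda^\omega$.*

*(b) All vertical links outside row $j$ equal $\mathsf e$.*

*(c) For $h\in\mathsf H$,*

$$\sum_{b\text{ horizontal}}|\partial_hU_b|^2\leqslant m_2^2\varepsilon^2\|h\|_{\mathsf H}^2,\qquad\sum_{b\text{ in row }j}|\partial_hU_b|^2\leqslant m_1T\|h\|_{\mathsf H}^2 .$$

*Proof.* The interior vertical links outside row $j$ join each interior vertex to the boundary by a unique path. A unique gauge transformation supported on interior vertices sets them all to $\mathsf e$. By invariance of Haar measure, invariant functions have the same law under $\mu_\Lambda^\omega$ as under the measure with these links fixed to $\mathsf e$. We work with the latter.

Write $S_x=V_{x,j}$, so that $S_0=\mathsf e$ and $S_{m_1}=a$. Put $X_{x,y}=U_{x,y}$ for $y\neq j$, and $X_{x,j}=S_{x-1}^{-1}U_{x,j}S_{x-1}$. Since $H_{x,0}=H_{x,m_2}=\mathsf e$, we have

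$$H_{x,y}^{-1}=X_{x,1}\cdots X_{x,y}\quad(y<j),\qquad H_{x,y}=X_{x,y+1}\cdots X_{x,m_2}\quad(y\geqslant j).$$

Let $L_x=X_{x,1}\cdots X_{x,j-1}$ and $R_x=X_{x,j}\cdots X_{x,m_2}$. The definition of $X_{x,j}$ reads $S_x=L_xS_{x-1}R_x$. Hence

$$S_x=L_x\cdots L_1R_1\cdots R_x .$$

Regard $S_{m_1}$ for a moment as a free variable. The map from the free links to $(X_{x,y})$ is then a triangular bijection preserving Haar measure. Moreover, $p_{\varepsilon^2}(U_{x,y})=p_{\varepsilon^2}(X_{x,y})$. So the $X_{x,y}$ are independent with density $p_{\varepsilon^2}$, conditioned on

$$L_{m_1}\cdots L_1R_1\cdots R_{m_1}=a.$$

Listed in the order of this product, they are the increments $\gamma_{(i-1)\varepsilon^2}^{-1}\gamma_{i\varepsilon^2}$ of a bridge with law $\nu_a^T$. This defines $U(\gamma)$, and proves (a) and (b).

Every free link variable, or its inverse, is a product of consecutive increments. It therefore has the form $\gamma_s^{-1}\gamma_t$, and

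$$|\partial_hU_b|^2=|h_t-h_s|^2\leqslant(t-s)\int_s^t|\dot h|^2 .$$

For each of the at most $m_1$ free links in row $j$, this is at most $T\|h\|_{\mathsf H}^2$.

For a horizontal link in column $x$, the interval $[s,t]$ lies in the set of times occupied by $L_x$ and $R_x$. These sets have measure $m_2\varepsilon^2$ and do not overlap for different $x$. Each column contains at most $m_2$ free horizontal links, and (c) follows. ∎

**Proposition 13.** *Let $G$ be simply connected, and let $C_G$ be the Poincaré constant of its Haar measure. For every rectangle and every $\omega$,*

$$C_{\rm P}(\mu_\Lambda^\omega)\leqslant8C_G+2\varepsilon^2\max\{m_1,m_2\}^2\cdot\Gamma(m_1m_2\varepsilon^2).$$

*Proof.* Write $\mu=\mu_\Lambda^\omega$, and suppose first that $f$ is invariant. Then each $|\nabla_bf|^2$ is also invariant.

Fix $j$. The boundary with the link $V_{m_1,j}$ removed is a path. A deterministic gauge transformation therefore puts $\omega$ in the form required by Lemma 12, without changing any $\mu(|\nabla_bf|^2)$. For $F=f(U(\gamma))$, part (c) of that lemma and the Cauchy–Schwarz inequality give

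$$|DF|^2\leqslant2m_2^2\varepsilon^2\sum_{b\text{ horizontal}}|\nabla_bf|^2+2m_1T\sum_{b\text{ in row }j}|\nabla_bf|^2 .$$

Since $m_1T=m_2\cdot m_1^2\varepsilon^2$, Corollary 9 yields

$$\mathrm{var}_\mu(f)\leqslant2\Gamma(T)\,\varepsilon^2\Big\{m_2^2\sum_{b\text{ horizontal}}\mu(|\nabla_bf|^2)+m_2\cdot m_1^2\sum_{b\text{ in row }j}\mu(|\nabla_bf|^2)\Big\}.$$

The left side does not depend on $j$, and different rows have no link in common. Averaging over the $m_2$ values of $j$ removes the extra factor $m_2$:

$$\mathrm{var}_\mu(f)\leqslant2\Gamma(T)\,\varepsilon^2\max\{m_1,m_2\}^2\cdot\mathcal E(\mu,f).$$

For general $f$, let $\bar f$ be its average over gauge transformations at interior vertices. Then $\mathrm{var}_\mu(f)=\mathrm{var}_\mu(\bar f)+\mu((f-\bar f)^2)$, and $\mathcal E(\mu,\bar f)\leqslant\mathcal E(\mu,f)$ by Jensen's inequality.

Each vertex meets four links, and each link has two ends. The tensorised Poincaré inequality for Haar measure therefore gives $\mu((f-\bar f)^2)\leqslant8C_G\cdot\mathcal E(\mu,f)$. ∎

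### 4.2 Large rectangles, tori and the plane

*Proof of Theorem 3.* **(a)** Let $m_*=\lceil\delta/\varepsilon\rceil$ and $C(m_1,m_2)=\sup_\omega C_{\rm P}(\mu_\Lambda^\omega)$.

Suppose first that $m_*\leqslant m_1,m_2\leqslant12m_*$. If $\varepsilon\leqslant\delta$, then $\varepsilon m_i\in[\delta,24\delta]$. Proposition 13 and Corollary 9 then bound $C(m_1,m_2)$ in terms of $G$ and $\delta$. If $\varepsilon>\delta$, there are at most $144$ plaquettes. The density with respect to product Haar measure is then bounded above and below in terms of $\kappa(\delta^2)$, and the same conclusion follows.

Now let $m_1\geqslant12m_*$ and $m_2\geqslant m_*$. Put

$$k=\big\lfloor(m_1/(12m_*))^{1/2}\big\rfloor,\qquad w=km_*,\qquad x_i=\lceil m_1/3\rceil+(i-1)w\quad(1\leqslant i\leqslant k).$$

For each $i$, cover $\Lambda$ by the rectangles over $[0,x_i+w]$ and $[x_i,m_1]$. Both widths lie in $[m_1/3,2m_1/3]$, and the overlap is a strip of area at least $k\delta^2$.

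Let $X$ and $Y$ consist of the free links that are not interior to the first and second rectangle respectively. Their joint density is a function of $X$, times a function of $Y$, times the integrated weight of the strip. By (2), Lemma 6 applies with constant $\kappa(k\delta^2)$. Given $X$ or $Y$, the remaining links have a Yang–Mills law on the corresponding rectangle.

Only the interior links of the strip are counted twice, and these sets are disjoint for different $i$. Averaging over $i$ gives

$$C(m_1,m_2)\leqslant\kappa(k\delta^2)\cdot\Big(1+\frac1k\Big)\cdot\max_{m_1/3\leqslant m\leqslant2m_1/3}C(m,m_2).$$

The prefactor is at most $1+C(m_*/m_1)^{1/2}$, with $C=C(G,\delta)$. The widths decrease geometrically under iteration, so the product of the prefactors is bounded. Reducing first $m_1$ and then $m_2$ brings us to the case already treated.

**(b)** Split $\mathbb Z/m_1$ into four consecutive arcs $I_1,\dots,I_4$, each of length at least $m_1/7$. The cylinders over $I_1\cup I_2\cup I_3$ and $I_3\cup I_4\cup I_1$ cover the torus and overlap in two annuli. By (2), Lemma 6 applies with constant $\kappa(\delta^2/49)^2$.

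In the same way, cover each cylinder by two rectangles, by splitting $\mathbb Z/m_2$. These overlap in two discs, and the same constant applies. The four rectangles have sides of length at least $3\delta/7$, so (a) applies to them. Hence $C_{\rm P}(\mu_{\mathbb T})\leqslant4\kappa(\delta^2/49)^4\cdot C(G,3\delta/7)$.

**(c)** Let $f$ depend on the links of a rectangle $\Lambda_0$. Let $\Lambda$ be a large square around it, and let $A$ be the area of the annulus between them. By (2), the marginals of $\mu_\Lambda^\omega$ and $\mu_\infty$ on $\Lambda_0$ have a density ratio between $\kappa(A)^{-1}$ and $\kappa(A)$. Letting $\Lambda$ increase to the plane in (a) proves (c).

Finally, if $G$ is semisimple, its universal cover $\tilde G$ is compact. We give $\tilde G$ the lifted metric. On a rectangle, $\mu_\infty$ is generated by independent Haar variables on a spanning tree, together with independent variables of density $p_{\varepsilon^2}$, one for each plaquette. The covering homomorphism preserves this description and is a local isometry. The inequality for $G$ thus follows by lifting $f$ to $\tilde G$. ∎

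### 4.3 Negative results

*Proof of Proposition 4.* **(a)** The group has a non-trivial homomorphism to $\mathrm U(1)$. Write its value at $U_q$ as $e^{\mathrm i\theta_q}$. Under $\mu_\infty$, the $\theta_q$ are independent centred Gaussians modulo $2\pi$, with variance $\sigma^2\varepsilon^2$ for some $\sigma>0$.

Let $f=\sum_q\sin\theta_q$, the sum being over an $m\times m$ square. Then $\mathrm{var}(f)\geqslant cm^2\varepsilon^2$. For a link between two plaquettes $q,q'$ of the square, $|\nabla_bf|=\sigma|\cos\theta_q-\cos\theta_{q'}|$, which has mean square $O(\varepsilon^4)$. Thus $\mathcal E(\mu_\infty,f)\leqslant C(m^2\varepsilon^4+m)$. Now let $m\to\infty$.

**(b)** Use Lemma 12 with $j=1$ and $a=\mathsf e$; here $T\in[1,4]$. Let $\zeta:G\to[0,1]$ be a smooth class function, equal to $1$ near $\mathsf e$ and supported well inside the injectivity radius. When every $U_q$ lies within that radius, join the points $\gamma_{i\varepsilon^2}$ by minimising geodesics. Set

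$$f=\mathbf 1\{\text{the resulting loop is contractible}\}\cdot\prod_q\zeta(U_q).$$

The indicator is locally constant near the support of the product, so $f$ is smooth. Its gradient at $b$ is bounded, and vanishes unless $\zeta(U_q)\neq1$ for a plaquette containing $b$. Each increment of the bridge has density at most $Cp_{\varepsilon^2}$. Therefore $\mathcal E(\mu_\Lambda^\omega,f)\leqslant C\varepsilon^{-2}\exp(-c\varepsilon^{-2})$.

With probability tending to one, $f$ is the indicator that the Brownian loop itself is contractible. The probability of that event is a continuous function of $T$ with values in $(0,1)$. Hence $\mathrm{var}(f)\geqslant c$.

**(c)** Fix a non-trivial irreducible character, with eigenvalue $-\lambda$ under $\frac12\Delta$. Let $W_k$ be its real part, evaluated at the holonomy around $[-k,k]^2$. Put $m=\lceil1/\varepsilon\rceil$ and $f=m^{-1}\sum_{k=m}^{2m-1}W_k$.

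The loops are disjoint and each has at most $16m$ links, so $\mathcal E(\mu_\infty,f)\leqslant C$. The enclosed areas $A_k$ lie in $[4,64]$. For $k\leqslant k'$, integrating out the annulus between the two loops gives

$$\mathrm{cov}(W_k,W_{k'})=e^{-\lambda(A_{k'}-A_k)}\,\mathrm{var}(W_k)\geqslant c.$$

Hence $\mathrm{var}(f)\geqslant c$. ∎

**Example 14 (Wilson's action).** The choice of action in Theorem 3 matters. Take $G=\mathrm{SU}(N)$ with $N\geqslant5$, and replace the plaquette weight by $\exp(\beta\,\mathrm{Re\,tr}\,U_q)$. The central element $e^{2\pi\mathrm i/N}\mathrm{Id}$ is a strict local, but not global, maximum of $\mathrm{Re\,tr}$. Let $f$ be a smooth function of one plaquette variable, equal to $1$ near this element and supported in a small neighbourhood of it. On the plane, Laplace's method gives $\mathrm{var}(f)\geqslant e^{c\beta}\mathcal E(f)$ for large $\beta$. So Wilson's action has no uniform gap for these groups.

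## 5 Discussion

The closest earlier results are those of [11, 13, 26] described in the introduction. For fixed $\varepsilon$, a volume-independent gap in two dimensions is within reach of the classical theory of strong spatial mixing [27]. Indeed, Section 4.2 combined with a bounded perturbation argument gives a Poincaré constant $\exp(O(\varepsilon^{-4}))$. The content of Theorem 3 is that the constant is of order one. Inequalities uniform in the lattice spacing were obtained by renormalisation for the sine-Gordon and $\varphi^4$ models in [5, 6]. The role of topology in Proposition 4(b) has a one-dimensional counterpart in [10], and is known in simulations as topological freezing [21]. Local extrema like the one in Example 14 were noticed in [4].

Several ingredients are borrowed. The description of planar gauge fields by Brownian motion in $G$ is classical [14, 20]. The averaging over overlaps in Section 4.2 follows [7]. Steps 2 and 3 of Lemma 10 adapt the methods of Bismut [8] and of Capitaine, Hsu and Ledoux [9]. Lemma 11 is a quantitative form of the instability of strong constant fields in non-abelian gauge theory [24].

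WPIs were introduced in [25]. That they combine with a defective inequality to give a spectral gap goes back to that paper and to Aida [1]. On loop spaces, Gross proved the inequality (F4) and irreducibility [17, 18]. WPIs are due to Aida, with explicit rates in [12]. Spectral gaps can fail on other simply connected manifolds [15]; see also [2]. We know of no published source for Corollary 9, which we need uniformly in the endpoint and the duration, and so have proved it here. The route to the WPI through an irreducible kernel is the idea taken from [3].

Our results concern the lattice dynamics, uniformly in $\varepsilon$. We have not re-examined the convergence theory of [13], which is what is needed to apply Remark 5 to the process of [11]. The constants are not explicit, because (5) is qualitative. We do not know whether a uniform logarithmic Sobolev inequality holds, or whether Theorem 3 extends to Wilson's action for $\mathrm{SU}(2)$ and $\mathrm{SU}(3)$.

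## Appendix A. Notation

- For a probability measure $\pi$, $\pi(f)$ is the integral of $f$ and $\mathrm{var}_\pi(f)$ is its variance.
- $\mathrm{Ent}_\pi(f)=\pi(f\log f)-\pi(f)\log\pi(f)$, and $\|f\|_{\rm osc}=\operatorname{ess\,sup}f-\operatorname{ess\,inf}f$.
- $\nabla_b$ is the Riemannian gradient in the variable $U_b$. The inner product on $\mathfrak g$ is $\langle\cdot,\cdot\rangle$.
- Paths in $G$ are multiplied pointwise, and $\circ\,\mathrm d$ is the Stratonovich differential.
- Unspecified positive constants $c,C$ may change from line to line. They depend on $G$, its metric and any parameters indicated, but never on $\varepsilon$, the volume, $\omega$ or the endpoint $a$.

## References

[1] S. Aida. Uniform positivity improving property, Sobolev inequalities, and spectral gaps. *J. Funct. Anal.* 158, 1998.

[2] S. Aida. Asymptotics of spectral gaps on loop spaces over a class of Riemannian manifolds. arXiv:1401.6739.

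[3] C. Andrieu, A. Lee, S. Power and A. Q. Wang. Weak Poincaré inequalities for Markov chains: theory and applications. arXiv preprint, December 2023.

[4] C. Bachas and R. Dashen. Dynamic defects in lattice gauge theories. *Nucl. Phys. B* 210, 1982.

[5] R. Bauerschmidt and T. Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. *Comm. Pure Appl. Math.* 74, 2021.

[6] R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. *Comm. Pure Appl. Math.* 77, 2024.

[7] L. Bertini, N. Cancrini and F. Cesi. The spectral gap for a Glauber-type dynamics in a continuous gas. *Ann. Inst. H. Poincaré Probab. Statist.* 38, 2002.

[8] J.-M. Bismut. *Large Deviations and the Malliavin Calculus*. Birkhäuser, 1984.

[9] M. Capitaine, E. P. Hsu and M. Ledoux. Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces. *Electron. Commun. Probab.* 2, 1997.

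[10] P. Caputo, S. Ott and A. Shapira. Relaxation time and topology in 1D $O(N)$ models. arXiv preprint, 2024.

[11] A. Chandra, I. Chevyrev, M. Hairer and H. Shen. Langevin dynamic for the 2D Yang–Mills measure. *Publ. Math. IHÉS* 136, 2022.

[12] X. Chen, X.-M. Li and B. Wu. A concrete estimate for the weak Poincaré inequality on loop space. arXiv:0910.4846.

[13] I. Chevyrev and H. Shen. Invariant measure and universality of the 2D Yang–Mills Langevin dynamic. arXiv:2302.12160.

[14] B. K. Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. *Comm. Math. Phys.* 123, 1989.

[15] A. Eberle. Absence of spectral gaps on a class of loop spaces. *J. Math. Pures Appl.* 81, 2002.

[16] F. Gong and L. Wu. Spectral gap of positive operators and applications. *J. Math. Pures Appl.* 85, 2006.

[17] L. Gross. Logarithmic Sobolev inequalities on loop groups. *J. Funct. Anal.* 102, 1991.

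[18] L. Gross. Uniqueness of ground states for Schrödinger operators over loop groups. *J. Funct. Anal.* 112, 1993.

[19] E. P. Hsu. *Stochastic Analysis on Manifolds*. American Mathematical Society, 2002.

[20] T. Lévy. Yang–Mills measure on compact surfaces. *Mem. Amer. Math. Soc.* 166, 2003.

[21] M. Lüscher and S. Schaefer. Lattice QCD without topology barriers. *J. High Energy Phys.*, 2011.

[22] M.-P. Malliavin and P. Malliavin. Integration on loop groups. I. Quasi invariant measures. *J. Funct. Anal.* 93, 1990.

[23] G. Parisi and Y.-S. Wu. Perturbation theory without gauge fixing. *Sci. Sinica* 24, 1981.

[24] N. K. Nielsen and P. Olesen. An unstable Yang–Mills field mode. *Nucl. Phys. B* 144, 1978.

[25] M. Röckner and F.-Y. Wang. Weak Poincaré inequalities and $L^2$-convergence rates of Markov semigroups. *J. Funct. Anal.* 185, 2001.

[26] H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang–Mills at strong coupling. *Comm. Math. Phys.* 400, 2023.

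[27] D. W. Stroock and B. Zegarliński. The equivalence of the logarithmic Sobolev inequality and the Dobrushin–Shlosman mixing condition. *Comm. Math. Phys.* 144, 1992.
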